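\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
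\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}
\newcommand\CH{\widetilde{\HH}}
\newcommand\RH{\overline{\HH}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\bG{\mathbf{G}}
\newcommand\bH{\mathbf{H}}
\newcommand\bL{\mathbf{L}}
\newcommand\bP{\mathbf{P}}
\newcommand\bU{\mathbf{U}}
\newcommand\bb{\mathbf{b}}
\newcommand\cT{\mathcal{T}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fk{\mathfrak{k}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fP{\mathfrak{P}}
\newcommand\ol[1]{\overline{#1}}

\title[The Steinberg representation and completed cohomology]{Homological vanishing for the Steinberg representation and completed cohomology}
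\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every prime $p$, the completed cohomology with $\Q_p$-coefficients of every finite-index subgroup of $\SL_n(\Z)$ vanishes in degree $\binom{n}{2}-i$ for $n \geq i+3$. This is a $p$-adic counterpart of the Church--Farb--Putman conjecture, and it is part of a conjecture of Calegari--Emerton. The theorem extends to all simple groups over number fields, and it holds integrally if the number field has infinitely many units. The same method proves the Calegari--Emerton vanishing conjecture, after inverting $p$, for arithmetic hyperbolic manifolds of simplest type in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Borel--Serre duality turns the high-dimensional cohomology of an arithmetic group into its low-dimensional homology with coefficients in the Steinberg representation. Church--Farb--Putman \cite{CFP} conjectured that
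\[\HH^{\binom{n}{2}-i}(\SL_n(\Z);\Q)=0 \quad \text{for $n \geq i+2$}.\]
The cases $i=0,1,2$ are in \cite{LeeSzczarba, ChurchPutman, BMPSW}, and Deng \cite{Deng} has recently given a proof for all $i$ using automorphic forms. Those methods do not see torsion.

Extending work of Ash--Putman--Sam \cite{APS}, Miller--Patzt--Putman \cite{MPP} proved a vanishing theorem for the Steinberg homology of every reductive group over a field. They also showed that an integral vanishing theorem for $\SL_n(\Z)$ would follow from a weak form of Rognes' connectivity conjecture. That conjecture is open for $\Z$, and Br\"uck--Miller--Piterman \cite{BMP} have shown that Rognes' conjecture fails for a number of quadratic rings.

This paper studies the vanishing problem for completed cohomology, which assembles the mod $p^m$ cohomology of a whole $p$-adic tower of arithmetic groups. Here we can prove an unconditional theorem of slope one for all simple groups.

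\subsection{Steinberg representation}

Let $\bG$ be a connected semisimple group over $\Q$ of $\Q$-rank $r$, let $X$ be its symmetric space, and set $\nu=\dim X-r$. The Tits building $\cT(\bG)$ of parabolic $\Q$-subgroups has reduced homology only in degree $r-1$. That homology group is the Steinberg representation $\St(\bG)$. Call an arithmetic subgroup $\Gamma$ of $\bG(\Q)$ {\em small} if it is torsion-free and lies in the identity component of $\bG(\R)$. For such $\Gamma$, Borel--Serre \cite{BorelSerre} proved that $\Gamma$ has a finite classifying space and that
\begin{equation}
\label{eqn:duality}
\HH^{\nu-i}(\Gamma;M) \cong \HH_i(\Gamma;\St(\bG)\otimes M) \quad \text{for all $\Gamma$-modules $M$}.
\end{equation}
In particular, $\nu$ is the virtual cohomological dimension of every arithmetic subgroup.

\subsection{Completed cohomology}

Fix a prime $p$ and an arithmetic subgroup $\Gamma$ of $\bG(\Q)$. Embed $\bG$ in some $\GL_N$ so that $\Gamma \subset \GL_N(\Z)$, and let $\Gamma(p^k)$ be the kernel of reduction modulo $p^k$. The completed cohomology and homology of $\Gamma$ are
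\[\CH^j(\Gamma)=\varprojlim_m \varinjlim_k \HH^j(\Gamma(p^k);\Z/p^m) \quad \text{and} \quad \CH_j(\Gamma)=\varprojlim_k \HH_j(\Gamma(p^k);\Z_p).\]
They do not depend on the embedding. The space $\CH^j(\Gamma)[1/p]$ is the continuous dual of $\CH_j(\Gamma)[1/p]$, and it serves as a space of $p$-adic automorphic forms. See \cite{CESurvey} for a survey.

Let $\ell_0$ be the difference between the absolute ranks of $\bG(\R)$ and of a maximal compact subgroup, and set $q_0=(\dim X-\ell_0)/2$.

\begin{conjecture}[{Calegari--Emerton \cite{CESurvey}}]
\label{conjecture:ce}
We have $\CH_j(\Gamma)=0$ for $j>q_0$.
\end{conjecture}

When $X$ is Hermitian, $p$-adic geometry has settled much of this. See Scholze \cite{Scholze} and Hansen--Johansson \cite{HansenJohansson}, and see Rodr\'iguez Camargo \cite{RodriguezCamargo} for all Shimura varieties with $p$ inverted. Those techniques are unavailable for $\SL_n(\Z)$ with $n\geq 3$, where $\nu=\binom{n}{2}$ and $q_0=\lfloor n^2/4 \rfloor$. For general $n$, the only case with $j\leq\nu$ that we know of in the literature is $j=\nu$, which follows from \cite{CESurvey}.

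\subsection{Special linear groups}

Our first result is as follows.

\begin{maintheorem}
\label{maintheorem:sl}
Let $\Gamma$ be a finite-index subgroup of $\SL_n(\Z)$. Then
\[\CH^{\binom{n}{2}-i}(\Gamma)[1/p]=0 \quad \text{for $n \geq i+3$}.\]
\end{maintheorem}

\begin{remark}
For $n=4$, this is all of Conjecture \ref{conjecture:ce} with $p$ inverted. The range $n \geq i+2$ of Church--Farb--Putman would be false here, since $\CH^1(\SL_2(\Z))[1/p]\neq 0$.
\end{remark}

\begin{remark}
The rational cohomology of the groups in the tower does not vanish, even for $i=0$; see \cite{LeeSzczarba}. Theorem \ref{maintheorem:sl} is a statement about torsion coefficients. It says that for $n\geq i+3$ there is a constant $c$, independent of $k$ and $m$, such that for every $\xi \in \HH^{\binom{n}{2}-i}(\Gamma(p^k);\Z/p^m)$ the class $p^c\xi$ dies further up the tower.
\end{remark}

\subsection{Simple groups}

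Assume that $\bG$ is almost $\Q$-simple with $r \geq 1$. By restriction of scalars, this covers every isotropic simple group over a number field. The relative root system $\Phi$ of $\bG$ is irreducible. Let $\bb(\Phi)$ be as in Table \ref{table:bounds}.

\begin{table}[ht]
\begin{tabular}{r|l}
$\Phi$ (of rank $r$) & $\bb(\Phi)$\\
\hline
$\mathrm{A}_r$, $\mathrm{B}_r$, $\mathrm{C}_r$, $\mathrm{BC}_r$, $\mathrm{F}_4$, $\mathrm{G}_2$ & $r-2$\\
$\mathrm{D}_r$ with $r\geq 4$ & $r-3$\\
$\mathrm{E}_6$, $\mathrm{E}_7$, $\mathrm{E}_8$ & $r-4$
\end{tabular}
\medskip
\caption{The vanishing ranges.}
\label{table:bounds}
\end{table}

\begin{maintheorem}
\label{maintheorem:simple}
Let $\bG$ be an isotropic almost $\Q$-simple group with relative root system $\Phi$, and let $\Gamma$ be an arithmetic subgroup of $\bG(\Q)$. Then
\[\CH^{\nu-i}(\Gamma)[1/p]=\CH_{\nu-i}(\Gamma)[1/p]=0 \quad \text{for $i \leq \bb(\Phi)$}.\]
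\end{maintheorem}

Theorem \ref{maintheorem:sl} is the case $\bG=\SL_n$.

\subsection{Integral theorem}

If there are infinitely many units, then a simpler argument gives a better range without inverting $p$. For $\SL_n$, it is exactly the Church--Farb--Putman range.

\begin{maintheorem}
\label{maintheorem:integral}
Let $F$ be a number field other than $\Q$ or an imaginary quadratic field, let $\bG$ be a connected semisimple group over $F$ of $F$-rank $r$, and let $\Gamma$ be an arithmetic subgroup of $\bG(F)$ of virtual cohomological dimension $\nu$. Then
\[\varinjlim_k \HH^{\nu-i}(\Gamma(p^k);\Z/p^m)=0 \quad \text{for $i \leq r-1$ and $m \geq 1$}.\]
\end{maintheorem}

\subsection{Hyperbolic manifolds}

Our method also applies with totally geodesic hypersurfaces in place of parabolic subgroups. For hyperbolic manifolds it then reaches the middle dimension.

Let $F$ be a totally real field and let $Q$ be a quadratic form on $F^{m+1}$ that has signature $(m,1)$ at one real place and is definite at the others. The symmetric space of $\bG=\Res_{F/\Q}\SO(Q)$ is hyperbolic $m$-space. The arithmetic subgroups of $\bG(\Q)$ are the {\em arithmetic hyperbolic lattices of simplest type}. Up to commensurability, they include all arithmetic lattices in $\SO(m,1)$ if $m$ is even, and all non-cocompact ones for every $m$. Here $q_0=\lfloor m/2 \rfloor$.

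\begin{maintheorem}
\label{maintheorem:hyperbolic}
Let $\Gamma$ be an arithmetic hyperbolic lattice of simplest type in dimension $m \geq 2$. Then:
\begin{itemize}
\item $\CH^j(\Gamma)[1/p]=\CH_j(\Gamma)[1/p]=0$ for $j>m/2$; and
\item $\CH_j(\Gamma)[1/p]$ has codimension\footnote{This refers to its structure as a module over the Iwasawa algebra; see \S \ref{section:codimension}.} at least $m-2j$ for $j \leq m/2$.
\end{itemize}
\end{maintheorem}

The first part is Conjecture \ref{conjecture:ce} for these groups with $p$ inverted. Calegari--Emerton also predict that $\CH_j(\Gamma)$ has codimension greater than $\ell_0+q_0-j$ for $j<q_0$. With $p$ inverted, this follows from the second part. None of our theorems require $\Gamma$ to be a congruence subgroup.

\subsection{Method of proof}

By duality, vanishing in high degrees follows from lower bounds on the codimension of low-degree homology. Calegari--Emerton \cite{CESurvey} observed that the vanishing of $\ell^2$-Betti numbers gives codimension at least $1$. Our task is to raise this bound by induction on the rank.

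The usual approach, as in \cite{APS, MPP}, is to let $\Gamma$ act on a highly connected complex and to analyze the stabilizers using a theorem of Reeder \cite{Reeder}. This shows that codimension does not drop as the rank goes up. To make it grow, we use a subcomplex of the building that is $p$-adically concentrated near a single vertex. The resulting constraint on the characteristic variety involves only the directions in one parabolic subalgebra. As we vary the vertex these subalgebras have zero intersection, and this forces the codimension up by one.

Subcomplexes defined by congruence conditions go back to Charney \cite{Charney}, and Calegari--Emerton \cite{CEStable} used generation by smaller groups to bound the size of completed homology in the stable range. The use of hypersurfaces is in the spirit of the Lefschetz theorems of Bergeron--Clozel \cite{BergeronClozel}.

\subsection{What is not proved}

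We do not settle the integral conjectures of \cite{MPP}, which concern $\SL_n(\Z)$ itself and not a tower. In Theorems \ref{maintheorem:sl}, \ref{maintheorem:simple}, and \ref{maintheorem:hyperbolic} we must invert $p$, because we do not have a mod $p$ version of Lemma \ref{lemma:base} below. Finally, for $\SL_n(\Z)$ our range is linear in $n$, while that of Conjecture \ref{conjecture:ce} is quadratic.

\subsection{Outline}

The algebraic mechanism for gaining codimension is in \S \ref{section:iwasawa}, and \S \ref{section:homology} applies it to the homology of arithmetic groups. We construct our subcomplexes of the building in \S \ref{section:building}. Theorems \ref{maintheorem:simple}, \ref{maintheorem:integral}, and \ref{maintheorem:hyperbolic} are proved in \S \ref{section:proofsimple}, \S \ref{section:proofintegral}, and \S \ref{section:proofhyperbolic}.

\subsection{Conventions}

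The prime $p$ is fixed throughout. Modules over Iwasawa algebras are right modules. Outside \S \ref{section:proofintegral}, algebraic groups and their subgroups are defined over $\Q$, and their Lie algebras are taken over $\Q_p$. We write $\RH$ for reduced homology, to keep it apart from completed homology.

\section{Iwasawa algebras and codimension}
\label{section:iwasawa}

This section recalls the dimension theory of Iwasawa modules and then proves the lemma that drives our inductions.

\subsection{Codimension}
\label{section:codimension}

For a compact $p$-adic Lie group $K$, the ring $\Z_p[[K]]$ is Noetherian. Set $\Lambda(K)=\Z_p[[K]][1/p]$. The {\em codimension} of a finitely generated $\Lambda(K)$-module $M$ is
\[\codim M=\inf\{a \mid \Ext^a_{\Lambda(K)}(M,\Lambda(K))\neq 0\},\]
so $\codim 0=\infty$.

If $H$ is a closed subgroup of $K$, then $\Z_p[[K]]$ is a product of copies of the Noetherian ring $\Z_p[[H]]$. Hence $\Lambda(K)$ is flat over $\Lambda(H)$. If $H$ is open, then $\Lambda(K)$ is free of finite rank over $\Lambda(H)$ on both sides, so $-\otimes_{\Lambda(H)}\Lambda(K)$ preserves codimension.

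\subsection{Characteristic varieties}

Assume now that $K$ is uniform, i.e., that $K=\exp(\fk)$ for a $\Z_p$-Lie lattice $\fk$ with $[\fk,\fk]\subset 2p\fk$. Set $\ol{\fk}=\fk/p\fk$. The ring $\Lambda(K)$ is a domain. Filtering by powers of the maximal ideal gives an isomorphism
\[\gr \F_p[[K]] \cong \Sym(\ol{\fk})\]
that is natural in $K$; see \cite[Chapter 7]{DDMS}.

For a finitely generated $\Lambda(K)$-module $M$, pick a finitely generated $\Z_p[[K]]$-submodule $M^{\circ}$ with $M=M^{\circ}[1/p]$. The {\em characteristic variety} $\Ch(M)$ is the set of prime ideals of $\Sym(\ol{\fk})$ in the support of $\gr(M^{\circ}/pM^{\circ})$. We use the following standard facts; see \cite[\S 3]{ArdakovWadsley}.
\begin{itemize}
\item The set $\Ch(M)$ does not depend on $M^{\circ}$.
\item If $M'\subset M$, then $\Ch(M)=\Ch(M')\cup\Ch(M/M')$.
\item We have $\codim M=\inf\{\hgt\fP \mid \fP\in\Ch(M)\}$, where $\hgt$ denotes height.
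\end{itemize}
For an arbitrary module $M$, let $\Ch(M)$ be the union of the characteristic varieties of its finitely generated submodules.

\begin{definition}
Let $\fa$ be a subspace of $\ol{\fk}$. A $\Lambda(K)$-module $M$ has {\em codimension at least $c$ along $\fa$} if for all $\fP\in\Ch(M)$, the prime ideal $\fP\cap\Sym(\fa)$ of $\Sym(\fa)$ has height at least $c$.
\end{definition}

The class of such modules is closed under subquotients, extensions, and arbitrary direct sums.

\begin{lemma}
\label{lemma:height}
Let $\fP$ be a prime ideal of $\Sym(\ol{\fk})$, and for a subspace $\fa\subset\ol{\fk}$ set $h(\fa)=\hgt(\fP\cap\Sym(\fa))$. Then $h(\fa)\leq h(\fb)$ if $\fa\subset\fb$, and for all $\fa$ and $\fb$ we have
\[h(\fa)+h(\fb)\leq h(\fa+\fb)+h(\fa\cap\fb).\]
\end{lemma}
\begin{proof}
Let $E_{\fa}$ be the subfield generated by $\fa$ in the fraction field of $\Sym(\ol{\fk})/\fP$, and let $\rho(\fa)$ be its transcendence degree over $\F_p$. Then $h(\fa)=\dim\fa-\rho(\fa)$. Adjoining one vector raises $\rho$ by at most $1$, which gives the first claim. A transcendence basis for $E_{\fb}$ over $E_{\fa\cap\fb}$ contains one for $E_{\fa+\fb}$ over $E_{\fa}$. Thus $\rho(\fa+\fb)-\rho(\fa)\leq\rho(\fb)-\rho(\fa\cap\fb)$, which gives the second.
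\end{proof}

\subsection{Gaining codimension}

The following is our main tool.

\begin{lemma}[Codimension gain]
\label{lemma:gain}
Let $\fa_1,\ldots,\fa_N$ be subspaces of $\ol{\fk}$ whose intersection is $0$, and let $c\geq 1$. If a finitely generated $\Lambda(K)$-module $M$ has codimension at least $c$ along each $\fa_j$, then $\codim M\geq c+1$.
\end{lemma}
\begin{proof}
Suppose that some $\fP\in\Ch(M)$ has height at most $c$, and define $h$ as in Lemma \ref{lemma:height}. By that lemma $h(\fa)\leq c$ for all $\fa$, and the subspaces with $h(\fa)=c$ are closed under intersection. They include the $\fa_j$, so $h(0)=c$. This contradicts $h(0)=0$.
\end{proof}

\subsection{Induced modules}

For a $\Q_p$-subspace $\fq$ of $\fk\otimes\Q_p$, let $\ol{\fq}$ be the image of $\fq\cap\fk$ in $\ol{\fk}$. We call it the {\em reduction} of $\fq$. Say that a closed subgroup $H$ of $K$ with Lie algebra $\fh$ is {\em saturated} if $H=\exp(\fh\cap\fk)$. In that case $H$ is uniform and $\gr\F_p[[H]]$ is the subring $\Sym(\ol{\fh})$ of $\Sym(\ol{\fk})$.

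\begin{lemma}
\label{lemma:induced}
Let $H\subset K$ be saturated with Lie algebra $\fh$, and let $M$ be a finitely generated $\Lambda(H)$-module with $\codim M\geq c$. Then $M\otimes_{\Lambda(H)}\Lambda(K)$ has codimension at least $c$ along every subspace containing $\ol{\fh}$.
\end{lemma}
\begin{proof}
Choose $M^{\circ}$ as above and set $M_1=M^{\circ}/pM^{\circ}$. By flatness $M^{\circ}\otimes_{\Z_p[[H]]}\Z_p[[K]]$ has no $p$-torsion. The characteristic variety of the induced module is therefore the support of
\[\gr\left(M_1\otimes_{\F_p[[H]]}\F_p[[K]]\right).\]
This is generated over $\Sym(\ol{\fk})$ by the image of $\gr M_1$, so it is killed by the annihilator of $\gr M_1$ in $\Sym(\ol{\fh})$. Each $\fP$ in its support thus satisfies $\fP\cap\Sym(\ol{\fh})\in\Ch(M)$. Now apply the first part of Lemma \ref{lemma:height}.
\end{proof}

\subsection{Choosing a uniform subgroup}

Subspaces with zero intersection can have reductions that meet. We avoid this by adapting $K$ to the subspaces.

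\begin{lemma}
\label{lemma:choosek}
Let $\bG$ be a linear algebraic group with Lie algebra $\fg$, and let $\fq_1,\ldots,\fq_N$ be subspaces of $\fg$ whose intersection is $0$. There is a lattice $\fk_0\subset\fg$ such that for all $e\gg0$, the group $K=\exp(p^e\fk_0)$ is a uniform open subgroup of $\bG(\Q_p)$ with the following properties:
\begin{itemize}
\item[(i)] The intersection of the $\ol{\fq}_j$ is $0$.
\item[(ii)] For every algebraic subgroup $\bH$ of $\bG$, the subgroup $K\cap\bH(\Q_p)$ is saturated.
\item[(iii)] For each $j$, the set of subspaces $\fq$ with $\ol{\fq}=\ol{\fq}_j$ is open in the Grassmannian, is stable under $K$, and does not depend on $e$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a lattice $L_j$ in each $\fg/\fq_j$, and let $\fk_0$ be the preimage of $\bigoplus L_j$ under the injection $\fg\rightarrow\bigoplus\fg/\fq_j$. If $x\in\fk_0$ lies in $\fq_j+p\fk_0$ for all $j$, then it maps into $\bigoplus pL_j$ and hence lies in $p\fk_0$. Scaling the lattice does not change reductions, so (i) holds.

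For (ii), embed $\bG$ in a general linear group and take $e$ so large that $\fk=p^e\fk_0$ consists of matrices divisible by $p^2$. For $x\in\fk$, the map $t\mapsto\exp(tx)$ is then given by a convergent power series on $\Z_p$. It lands in $\bH$ as soon as infinitely many of its values do, so $\exp(x)\in\bH(\Q_p)$ if and only if $x$ lies in the Lie algebra of $\bH$.

For (iii), the set in question is a fiber of the reduction map on the Grassmannian of $\fk_0$, and the adjoint action of $K$ on $\ol{\fk}$ is trivial.
\end{proof}

\section{Homology with Iwasawa coefficients}
\label{section:homology}

In this section $\bG$ is a connected semisimple group, $\Gamma$ is an arithmetic subgroup of $\bG(\Q)$, and $A$ is either $\Z$ or $\St(\bG)$. We define the codimensions we want to bound, give the base case for our inductions, and explain how to use an action on a poset.

\subsection{The codimensions}

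Let $K$ be a compact open subgroup of $\bG(\Q_p)$ containing $\Gamma$. Letting $\Gamma$ act on $\Lambda(K)$ by left multiplication, we get right $\Lambda(K)$-modules $\HH_d(\Gamma;A\otimes\Lambda(K))$. If $\Gamma$ is small, they are finitely generated: use the finite classifying space, together with \eqref{eqn:duality} if $A=\St(\bG)$. If $\Gamma_1\subset\Gamma$ has finite index, then the transfer shows that
\begin{equation}
\label{eqn:transfer}
\HH_d(\Gamma;A\otimes\Lambda(K)) \ \text{ is a direct summand of } \ \HH_d(\Gamma_1;A\otimes\Lambda(K)).
\end{equation}
The modules are thus finitely generated for all $\Gamma$. Define
\[c_d(\Gamma;A)=\codim\HH_d(\Gamma;A\otimes\Lambda(K)).\]
By \S \ref{section:codimension} this does not depend on $K$, and by \eqref{eqn:transfer} we have $c_d(\Gamma;A)\geq c_d(\Gamma_1;A)$. When proving lower bounds we may therefore shrink $\Gamma$ and $K$ freely.

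If $\bG$ is almost $\Q$-simple and $\bG(\R)$ is noncompact, then strong approximation shows that the closure $\ol{\Gamma}$ of $\Gamma$ is open in $\bG(\Q_p)$. By Shapiro's lemma and passage to the limit,
\begin{equation}
\label{eqn:shapiro}
\CH_j(\Gamma)[1/p]\cong\HH_j(\Gamma;\Lambda(\ol{\Gamma})).
\end{equation}

\subsection{Codimension one}

The following is due to Calegari--Emerton \cite{CESurvey}. We recall the proof.

\begin{lemma}
\label{lemma:base}
If $j\neq\frac{1}{2}\dim X$, then $c_j(\Gamma;\Z)\geq1$ and $c_{\nu-j}(\Gamma;\St(\bG))\geq1$.
\end{lemma}
\begin{proof}
We can assume that $\Gamma$ is small and $K$ is uniform. By \eqref{eqn:duality}, we must show that $\HH_j(\Gamma;\Lambda(K))$ and $\HH^j(\Gamma;\Lambda(K))$ have rank $0$ over the Noetherian domain $\Lambda(K)$. Set $K_k=\exp(p^k\fk)$ and $\Gamma_k=\Gamma\cap K_k$. A theorem of Harris \cite{Harris} (see also \cite{BLLS}) says that the rank of a matrix over $\Lambda(K)$ is the limit of the $\Q_p$-ranks of its images over $\Q_p[K/K_k]$, divided by $[K:K_k]$. Apply this to the boundary maps of a finite free resolution for $\Gamma$. We see that both ranks equal
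\[\lim_{k\rightarrow\infty}\frac{\dim\HH_j(\Gamma_k;\Q)}{[\Gamma:\Gamma_k]}.\]
The $\Gamma_k$ are normal with trivial intersection, so by L\"uck \cite{Luck} this is the $j^{\text{th}}$ $\ell^2$-Betti number of $\Gamma$. For lattices in semisimple groups these vanish outside the middle dimension \cite{BorelL2, Gaboriau}.
\end{proof}

\subsection{Actions on posets}

Say that a poset $\cY$ with a strictly increasing rank function $\cY\rightarrow\{1,2,\ldots\}$ is {\em locally spherical} if for each $x$ of rank $s$, the reduced homology of $\cY_{<x}$ is free abelian and concentrated in degree $s-2$. Write $S_x=\RH_{s-2}(\cY_{<x})$, so $S_x=\Z$ if $s=1$.

\begin{example}
\label{example:folkman}
Let $\Omega$ be a spanning set of points in a projective space of dimension $s-1$. The nonempty proper subspaces spanned by points of $\Omega$ form the proper part of a geometric lattice of rank $s$. By Folkman \cite{Folkman} and passage to the direct limit over finite subsets of $\Omega$, its reduced homology is concentrated in degree $s-2$. This is its dimension, so that homology group is free abelian.
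\end{example}

Let $E\Gamma$ be a contractible free $\Gamma$-CW complex.

\begin{lemma}
\label{lemma:poset}
Let $\Gamma$ act on a locally spherical poset $\cY$, preserving ranks. Assume that there is a $\Gamma$-map from the $d$-skeleton of $E\Gamma$ to $|\cY|$. Then $\HH_d(\Gamma;A\otimes\Lambda(K))$ has a finite filtration whose pieces are subquotients of direct sums of modules
\[\HH_{d-s+1}(\Gamma_x;S_x\otimes A\otimes\Lambda(K)),\]
where $x\in\cY$ has rank $s\leq d+1$ and $\Gamma_x$ is its stabilizer.
\end{lemma}
\begin{proof}
Use $\Gamma$-equivariant homology with coefficients in $A\otimes\Lambda(K)$. In degree $d$, the homology of the $d$-skeleton of $E\Gamma$ surjects onto that of a point. Hence so does the homology of $|\cY|$. Filter $\cY$ by the subposets $\cY_s$ of elements of rank at most $s$. The ordinary homology of the pair $(|\cY_s|,|\cY_{s-1}|)$ is concentrated in degree $s-1$, where it is the direct sum of the $S_x$ over the $x$ of rank $s$. By Shapiro's lemma, the equivariant homology of this pair in degree $d$ is a direct sum of the displayed modules.
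\end{proof}

The stabilizers will be handled by the next lemma.

\begin{lemma}
\label{lemma:stabilizer}
Let $K$ be as in Lemma \ref{lemma:choosek}. Let $\bG'$ be a connected semisimple subgroup of $\bG$ with Lie algebra $\fg'$, let $\Delta\subset K\cap\bG(\Q)$ be a group normalizing $\bG'$, and assume that $\Gamma'=\Delta\cap\bG'(\Q)$ is arithmetic in $\bG'$. Let $A'$ be $\Z$ or $\St(\bG')$, and let $B$ be a $\Delta$-module whose restriction to $\Gamma'$ is a direct sum of copies of $A'$. If $c_t(\Gamma';A')\geq c$ for all $t\leq q$, then $\HH_q(\Delta;B\otimes\Lambda(K))$ has codimension at least $c$ along every subspace containing $\ol{\fg'}$.
\end{lemma}
\begin{proof}
Set $H=K\cap\bG'(\Q_p)$. By flatness, $\HH_t(\Gamma';B\otimes\Lambda(K))$ is a direct sum of copies of
\[\HH_t(\Gamma';A'\otimes\Lambda(H))\otimes_{\Lambda(H)}\Lambda(K).\]
For $t\leq q$ it therefore has the desired property, by Lemma \ref{lemma:induced}. Now use the Hochschild--Serre spectral sequence for $\Gamma'\lhd\Delta$. Computing with the bar resolution of $\Delta/\Gamma'$ shows that each $E^2$-term in row $t$ is a subquotient of a direct sum of copies of $\HH_t(\Gamma';B\otimes\Lambda(K))$.
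\end{proof}

\section{Subcomplexes of the building near a chamber}
\label{section:building}

Let $\bG$ be a connected semisimple group of positive $\Q$-rank. The chambers of $\cT(\bG)$ are the rational points of the variety of minimal parabolic subgroups. Let $\mathcal{F}$ be the compact, totally disconnected space of $\Q_p$-points of that variety. For an open set $W\subset\mathcal{F}$, say that an apartment of $\cT(\bG)$ {\em lies in} $W$ if all its chambers do. We show that the part of the building lying in a small neighborhood of a chamber is highly connected, provided that we are allowed to enlarge the neighborhood.

\subsection{Small apartments}

For a chamber $C$, let $\bU_C$ be the unipotent radical of the corresponding minimal parabolic subgroup. If $C'$ is opposite to $C$, then $u\mapsto uC'$ is an open immersion of $\bU_C$ into the variety of minimal parabolic subgroups. It identifies $\bU_C(\Q)$ with the set of chambers opposite to $C$.

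\begin{lemma}
\label{lemma:apartments}
Let $C$ be a chamber and let $W\subset\mathcal{F}$ be an open neighborhood of $C$. There exist a chamber $D$ and a compact open neighborhood $W'\subset W$ of $C$ such that every chamber in $W'$ belongs to an apartment that contains $D$ and lies in $W$.
\end{lemma}
\begin{proof}
We first find one apartment $\Sigma$ that contains $C$ and lies in $W$. Fix a chamber $C^-$ opposite to $C$. Since $\bG(\Q)$ is Zariski dense in $\bG$, some translate of a given apartment has all its chambers opposite to $C^-$. Translating further by $\bU_{C^-}(\Q)$, we can assume that it contains $C$. Its chambers are then $u_1C,\ldots,u_aC$ with $u_i\in\bU_{C^-}(\Q)$. Choose a cocharacter $\lambda$ of the maximal $\Q$-split torus fixing $C$ and $C^-$ whose weights on $\bU_{C^-}$ are all positive, and set $g=\lambda(p^k)$. Then $gu_iC=(gu_ig^{-1})C$ tends to $C$ in $\mathcal{F}$ as $k\rightarrow\infty$. For large $k$, translating by $g$ gives the desired $\Sigma$.

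Let $D$ be the chamber of $\Sigma$ opposite to $C$. Choose a compact open subgroup $V$ of $\bU_D(\Q_p)$ so small that it keeps each of the finitely many chambers of $\Sigma$ inside $W$. Set $W'=VC$. Each chamber in $W'$ is $uC$ for some $u\in V\cap\bU_D(\Q)$. The apartment $u\Sigma$ contains $uC$ and $D$, and it lies in $W$.
\end{proof}

\subsection{Equivariant maps}

The vertices of $\cT(\bG)$ have types indexed by the simple relative roots. For a set $J$ of types, let $\cT_J(W)$ be the union of the apartments lying in $W$, restricted to the simplices all of whose vertices have type in $J$.

\begin{lemma}
\label{lemma:equivariant}
Let $C$ be a chamber, let $W$ be an open neighborhood of $C$, and let $J$ be a set of $b\geq1$ types. There is an open subgroup $K_0$ of $\bG(\Q_p)$ such that for every subgroup $\Gamma$ of $K_0\cap\bG(\Q)$, there is a $\Gamma$-map from the $(b-1)$-skeleton of $E\Gamma$ to $\cT(\bG)$ with image in $\cT_J(W)$.
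\end{lemma}
\begin{proof}
We first observe that if $\mathcal{U}$ is a nonempty union of apartments containing a common chamber $D$, then its restriction $\mathcal{U}_J$ to the types in $J$ is $(b-2)$-connected. This is the usual proof of the Solomon--Tits theorem. We can assume that the union is finite. Order its chambers by increasing distance from $D$. Suppose that a face $\tau$ of a chamber $C'$ lies in an earlier chamber. Then $C'$ is not the projection of $D$ to $\tau$, so $\tau$ lies in a panel that $C'$ shares with a chamber $C''$ closer to $D$. Apartments are convex, so $C''$ belongs to $\mathcal{U}$. Our order is thus a shelling. Type-selected subcomplexes of shellable complexes are shellable \cite{Bjorner}, so the $(b-1)$-dimensional complex $\mathcal{U}_J$ is $(b-2)$-connected.

Applying Lemma \ref{lemma:apartments} repeatedly, choose compact open neighborhoods
\[W_0\subset W_1\subset\cdots\subset W_{b-1}\subset W\]
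of $C$ such that each pair $W_{k-1}\subset W_k$ is as in that lemma. By the previous paragraph, the inclusion $\cT_J(W_{k-1})\hookrightarrow\cT_J(W_k)$ factors through a $(b-2)$-connected complex. Lemma \ref{lemma:apartments} also shows that $\cT_J(W_0)$ is nonempty.

Let $K_0$ be the common stabilizer of the $W_k$, which is open. Then $\Gamma$ preserves each $\cT_J(W_k)$. Since $\Gamma$ acts freely on $E\Gamma$, we can extend over one orbit of cells at a time to map the $k$-skeleton equivariantly into $\cT_J(W_k)$ for $0\leq k\leq b-1$.
\end{proof}

\section{Vanishing for simple groups (Theorem \ref{maintheorem:simple})}
\label{section:proofsimple}

We first record the combinatorics behind Table \ref{table:bounds}. We then prove a bound on codimensions and deduce Theorem \ref{maintheorem:simple} from it.

\subsection{Tails of Dynkin diagrams}

\begin{lemma}
\label{lemma:tail}
Let $\Phi$ be an irreducible root system with $b=\bb(\Phi)\geq1$. There is a path $\alpha_1,\ldots,\alpha_b$ in its Dynkin diagram such that for $1\leq s\leq b$, deleting $\alpha_s$ leaves exactly the following components:
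\begin{itemize}
\item the path $\alpha_1,\ldots,\alpha_{s-1}$, which has type $\mathrm{A}_{s-1}$ and is empty if $s=1$; and
\item the diagram of an irreducible root system $\Phi_s$ with $\bb(\Phi_s)\geq b-s$.
\end{itemize}
\end{lemma}
\begin{proof}
In types $\mathrm{A}$, $\mathrm{B}$, $\mathrm{C}$, $\mathrm{BC}$, and $\mathrm{D}$, start at an end of the diagram farthest from any multiple edge or fork. Then $\Phi_s$ has the same type as $\Phi$ and rank $r-s$, where $\mathrm{D}_3$ means $\mathrm{A}_3$. In type $\mathrm{E}$, start at the end of a longest arm. The $\Phi_s$ then form a final segment of the list $\mathrm{E}_7,\mathrm{E}_6,\mathrm{D}_5,\mathrm{A}_4$, on which $\bb$ takes the values $3,2,2,2$. In type $\mathrm{F}_4$, start at the long end, which gives $\Phi_1=\mathrm{C}_3$ and $\Phi_2=\mathrm{A}_2$.
\end{proof}

\subsection{Codimension of Steinberg homology}

The following is stronger than Theorem \ref{maintheorem:simple}.

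\begin{theorem}
\label{theorem:strong}
Let $\bG$ be an isotropic almost $\Q$-simple group with relative root system $\Phi$, and let $\Gamma$ be an arithmetic subgroup of $\bG(\Q)$. Then
\[c_d(\Gamma;\St(\bG))\geq\bb(\Phi)+1-d \quad \text{for all $d\geq0$}.\]
\end{theorem}
\begin{proof}
Set $b=\bb(\Phi)$. There is nothing to prove if $d\geq b+1$, and in particular if the rank $r$ is $1$. We argue by induction on $r$.

\begin{step}
The theorem holds if $d=b$.
\end{step}

By Lemma \ref{lemma:base}, it is enough to check that $\nu-b\neq\frac{1}{2}\dim X$, i.e., that $2(r+b)\neq\dim X$. An irreducible root system of rank $r$ has at least $r(r+1)/2$ positive roots, so the Iwasawa decomposition gives
\[\dim X\geq r+\frac{r(r+1)}{2}>4r-4\geq2(r+b).\]
The strict inequality holds since $r^2-5r+8>0$.

From now on we assume that $0\leq d\leq b-1$. Let $\alpha_1,\ldots,\alpha_b$ be as in Lemma \ref{lemma:tail}. Say that a vertex of $\cT(\bG)$ has {\em rank} $s$ if it is a maximal parabolic subgroup of the type obtained by deleting $\alpha_s$. Call the vertices of rank $1$ {\em points}.

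\begin{step}
We choose $K$ and shrink $\Gamma$.
\end{step}

The intersection of the Lie algebras of all points is a proper ideal of $\fg$ defined over $\Q$, so it is $0$. We can thus choose points $\bP_1,\ldots,\bP_N$ whose Lie algebras $\fp_1,\ldots,\fp_N$ have zero intersection. Apply Lemma \ref{lemma:choosek} to these subspaces. Let $\Omega_j$ be the set of points whose Lie algebra has reduction $\ol{\fp}_j$.

Choose a chamber containing $\bP_j$. By Lemma \ref{lemma:choosek}(iii), it has an open neighborhood $W_j\subset\mathcal{F}$ such that the point of every chamber in $W_j$ belongs to $\Omega_j$. Apply Lemma \ref{lemma:equivariant} to $W_j$ and $J=\{\alpha_1,\ldots,\alpha_b\}$. The sets $\Omega_j$ do not depend on the exponent $e$ in Lemma \ref{lemma:choosek}, so we can take $e$ so large that $K$ is contained in all $N$ of the resulting open subgroups. Replace $\Gamma$ by $\Gamma\cap K$. It then preserves each $\Omega_j$.

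Set $M=\HH_d(\Gamma;\St(\bG)\otimes\Lambda(K))$. Since $b-d\geq1$ and the $\ol{\fp}_j$ have zero intersection, Lemma \ref{lemma:gain} (codimension gain) reduces us to proving that
\begin{equation}
\label{eqn:goal}
\text{$M$ has codimension at least $b-d$ along $\ol{\fp}_j$ for each $j$.}
\end{equation}
Fix $j$ for the rest of the proof.

\begin{step}
We construct a poset to which Lemma \ref{lemma:poset} applies.
\end{step}

Let $x$ be a vertex of rank $s$. By Lemma \ref{lemma:tail}, its link is the join of a building of type $\mathrm{A}_{s-1}$ and a building of type $\Phi_s$. The first is the flag complex of a projective space $\mathbb{P}_x$ of dimension $s-1$ \cite{Tits}. The nonempty proper subspaces of $\mathbb{P}_x$ are the vertices of rank less than $s$ incident to $x$, and its points are the points incident to $x$. If $s=1$, we take $\mathbb{P}_x=\{x\}$.

Let $\cY$ be the set of vertices $x$ of ranks $1,\ldots,b$ such that $\mathbb{P}_x$ is spanned by points of $\Omega_j$. Order it by incidence and rank. Its order complex is the full subcomplex of $\cT(\bG)$ on these vertices, and it is preserved by $\Gamma$. By Example \ref{example:folkman}, it is locally spherical.

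If $x$ belongs to an apartment $\Sigma$, then the points of $\Sigma$ incident to $x$ form a frame of $\mathbb{P}_x$. If $\Sigma$ lies in $W_j$, then these points are in $\Omega_j$. Hence $\cT_J(W_j)\subset|\cY|$. Since $d\leq b-1$, Lemma \ref{lemma:equivariant} provides the map required by Lemma \ref{lemma:poset}. To prove \eqref{eqn:goal}, it is now enough to carry out the following step.

\begin{step}
Let $x\in\cY$ have rank $s\leq d+1$, and set $q=d-s+1$. Then the module $\HH_q(\Gamma_x;S_x\otimes\St(\bG)\otimes\Lambda(K))$ has codimension at least $b-d$ along $\ol{\fp}_j$.
\end{step}

Let $\bP$ be the parabolic subgroup $x$, so $\Gamma_x=\Gamma\cap\bP(\Q)$. Reeder \cite[Proposition 1.1]{Reeder} proved that for a Levi factor $\bL$ of $\bP$, there is an isomorphism of $\bP(\Q)$-modules
\[\St(\bG)\cong\Ind_{\bL(\Q)}^{\bP(\Q)}\St(\bL).\]
By the double coset formula and Shapiro's lemma, our module is a direct sum of modules
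\begin{equation}
\label{eqn:levi}
\HH_q(\Gamma\cap\bL(\Q);S_x\otimes\St(\bL)\otimes\Lambda(K))
\end{equation}
for various Levi factors $\bL$ of $\bP$.

Fix such an $\bL$. Let $\bG'$ be its almost $\Q$-simple normal subgroup with relative root system $\Phi_s$, and set $\Gamma'=\Gamma\cap\bG'(\Q)$. The building of $\bL$ is the join of the flag complex of $\mathbb{P}_x$ with $\cT(\bG')$. The group $\bG'$ is contained in every parabolic subgroup that is a point or subspace of $\mathbb{P}_x$. This has two consequences:
\begin{itemize}
\item As a $\Gamma'$-module, $S_x\otimes\St(\bL)$ is a direct sum of copies of $\St(\bG')$.
\item Since $\mathbb{P}_x$ contains a point of $\Omega_j$, we have $\ol{\fg'}\subset\ol{\fp}_j$.
\end{itemize}
For $t\leq q$, the inductive hypothesis gives
\[c_t(\Gamma';\St(\bG'))\geq\bb(\Phi_s)+1-t\geq(b-s)+1-(d-s+1)=b-d.\]
Lemma \ref{lemma:stabilizer} now shows that \eqref{eqn:levi} has codimension at least $b-d$ along $\ol{\fp}_j$.
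\end{proof}

\subsection{Deducing vanishing}

\begin{proof}[Proof of Theorem \ref{maintheorem:simple}]
Let $K=\ol{\Gamma}$ and $\Lambda=\Lambda(K)$. By \eqref{eqn:shapiro} and \eqref{eqn:transfer}, it is enough to prove that $\HH_{\nu-i}(\Gamma_1;\Lambda)=0$ for $i\leq\bb(\Phi)$, where $\Gamma_1$ is a small finite-index subgroup of $\Gamma$.

Let $F_{\bullet}$ be a finite free resolution of $\Z$ over $\Z[\Gamma_1]$. Then $\Hom_{\Gamma_1}(F_{\bullet},\Lambda)$ is a finite complex of finitely generated free $\Lambda$-modules, and its $\Lambda$-dual computes $\HH_{\bullet}(\Gamma_1;\Lambda)$. Combining the universal coefficient spectral sequence with \eqref{eqn:duality}, we see that $\HH_{\nu-i}(\Gamma_1;\Lambda)$ is filtered by subquotients of the groups
\[\Ext^a_{\Lambda}\left(\HH_d(\Gamma_1;\St(\bG)\otimes\Lambda),\Lambda\right) \quad \text{with $a+d=i$}.\]
If $i\leq\bb(\Phi)$, then $a<\bb(\Phi)+1-d$, so these groups vanish by Theorem \ref{theorem:strong}.
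\end{proof}

\section{Integral vanishing (Theorem \ref{maintheorem:integral})}
\label{section:proofintegral}

In this section, algebraic groups and their Steinberg representations are taken over a number field $F$ with infinitely many units. Write $F_{(p)}=F\otimes\Q_p$. The gain in the induction now comes from units in the centers of Levi subgroups, so characteristic varieties are not needed.

\subsection{Injective coefficients}

For a profinite group $K$, an {\em injective $K$-module} will mean an injective object in the category of discrete $\F_p[K]$-modules. The module $C(K,\F_p)$ of locally constant functions is an example. Let $I$ be an injective $K$-module. We use three standard facts.
\begin{itemize}
\item The restriction of $I$ to a closed subgroup is injective.
\item If $Z$ is a closed normal subgroup, then $I^Z$ is an injective $K/Z$-module.
\item If $z\in K$ topologically generates a subgroup $Z\cong\Z_p$, then $z-1$ is surjective on $I$. Indeed, its cokernel is the continuous cohomology group $\HH^1(Z;I)=0$.
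\end{itemize}

\begin{lemma}
\label{lemma:integral}
Let $\bG$ be a connected semisimple group over $F$ of $F$-rank $r$, let $\Gamma$ be an arithmetic subgroup of $\bG(F)$, and let $K$ be a compact subgroup of $\bG(F_{(p)})$ containing $\Gamma$. For every injective $K$-module $I$, we have $\HH_i(\Gamma;\St(\bG)\otimes I)=0$ for $i\leq r-1$.
\end{lemma}
\begin{proof}
We use induction on $r$. The case $r=0$ is vacuous. By \cite[Proposition 4.1]{MPP}, there is an exact sequence of $\bG(F)$-modules
\[0\rightarrow\St(\bG)^{\otimes2}\rightarrow R_{r-1}\rightarrow\cdots\rightarrow R_0\rightarrow\St(\bG)\rightarrow0\]
in which $R_j$ is a direct sum of modules $\Ind_{\bL(F)}^{\bG(F)}\St(\bL)$ for Levi subgroups $\bL$ of semisimple $F$-rank $r-1-j$. Its terms are free abelian, so it stays exact after tensoring with $I$. By the associated spectral sequence, the double coset formula, and Shapiro's lemma, it is enough to prove the following. If $\bL$ is a Levi subgroup of semisimple $F$-rank $r'\leq r-1$, then
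\begin{equation}
\label{eqn:integrallevi}
\HH_q(\Gamma\cap\bL(F);\St(\bL)\otimes I)=0 \quad \text{for $q\leq r'$}.
\end{equation}

Let $\bL'$ be the derived subgroup of $\bL$, let $\Gamma'=\Gamma\cap\bL'(F)$, and let $K'$ be the closure of $\Gamma'$ in $K$. Choose a nontrivial central cocharacter $\lambda$ of $\bL$ defined over $F$ and a unit $u$ of infinite order. A suitable positive power $z$ of $\lambda(u)$ lies in $\Gamma$ and topologically generates a subgroup $Z\cong\Z_p$ of $K$. The image of $\lambda$ meets $\bL'$ in a finite group, so $Z\cap K'=1$. Thus $K'\times Z$ is a closed subgroup of $K$, and $I^Z$ is an injective $K'$-module.

The element $z$ acts trivially on $\St(\bL)=\St(\bL')$, and $z-1$ is surjective on $I$ with kernel $I^Z$. Hence
\[\HH_q(\Gamma'\times\langle z\rangle;\St(\bL)\otimes I)\cong\HH_{q-1}(\Gamma';\St(\bL')\otimes I^Z).\]
By induction, this vanishes for $q\leq r'$. Since $\Gamma'\times\langle z\rangle$ is normal in $\Gamma\cap\bL(F)$, the Hochschild--Serre spectral sequence gives \eqref{eqn:integrallevi}.
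\end{proof}

\subsection{Deducing vanishing}

\begin{proof}[Proof of Theorem \ref{maintheorem:integral}]
By the long exact coefficient sequences, it is enough to treat $m=1$. Replacing $\Gamma$ by $\Gamma(p^2)$ does not change the direct limit, so we can assume that $\Gamma$ is torsion-free. If $\Gamma$ is not small, then \eqref{eqn:duality} holds only up to a twist by a character with values in $\{\pm1\}$. For $p=2$ this twist is invisible. For odd $p$, the transfer lets us replace $\Gamma$ by a small normal subgroup whose index is a power of $2$. In either case, Shapiro's lemma and duality give
\[\varinjlim_k\HH^{\nu-i}(\Gamma(p^k);\F_p)\cong\HH^{\nu-i}(\Gamma;C(\ol{\Gamma},\F_p))\cong\HH_i(\Gamma;\St(\bG)\otimes C(\ol{\Gamma},\F_p)).\]
Lemma \ref{lemma:integral} shows that this vanishes for $i\leq r-1$.
\end{proof}

\section{Vanishing for hyperbolic manifolds (Theorem \ref{maintheorem:hyperbolic})}
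\label{section:proofhyperbolic}

Let $F$ and $Q$ and $\bG=\Res_{F/\Q}\SO(Q)$ be as in the introduction, and set $V=F^{m+1}$. The word {\em positive} will always refer to the real place at which $Q$ has signature $(m,1)$. We use the Klein model for the hyperbolic space $X$, so $X$ is an open ball in $\R^m$.

\subsection{Hyperplane arrangements}

Each $v\in V$ with $Q(v)$ positive determines a hyperplane $X_v\subset X$. Let $\Omega$ be a set of such vectors. Define $\cY(\Omega)$ to be the poset of nonzero positive definite subspaces of $V$ that are spanned by vectors in $\Omega$, ranked by dimension. By Example \ref{example:folkman}, it is locally spherical.

\begin{lemma}
\label{lemma:arrangement}
If the hyperplanes $X_v$ with $v\in\Omega$ are dense in the space of all hyperplanes of $X$, then $|\cY(\Omega)|$ is $(m-2)$-connected.
\end{lemma}
\begin{proof}
For a finite set $\mathcal{A}\subset\Omega$, let $X_{\mathcal{A}}$ be the union of the $X_v$ with $v\in\mathcal{A}$. A collection of these hyperplanes has nonempty intersection exactly when the corresponding vectors span a positive definite subspace. The intersection is then convex, and it determines and is determined by that subspace. The nerve lemma thus gives homotopy equivalences $|\cY(\mathcal{A})|\simeq X_{\mathcal{A}}$ compatible with enlarging $\mathcal{A}$.

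It is therefore enough to show that a map $f\colon S^k\rightarrow X_{\mathcal{A}}$ with $k\leq m-2$ becomes nullhomotopic when we enlarge $\mathcal{A}$. By density, we can add finitely many vectors whose hyperplanes bound a compact convex polyhedron $\Pi\subset X$ containing the image of $f$. The hyperplanes of the enlarged set $\mathcal{A}$ cut $\Pi$ into convex cells, and $\Pi\cap X_{\mathcal{A}}$ is the $(m-1)$-skeleton of this cell structure. Since $\Pi$ is contractible, that skeleton is $(m-2)$-connected.
\end{proof}

\subsection{Codimension}

By \eqref{eqn:shapiro}, the following is the second part of Theorem \ref{maintheorem:hyperbolic}.

\begin{theorem}
\label{theorem:stronghyperbolic}
Let $\Gamma$ be an arithmetic hyperbolic lattice of simplest type in dimension $m\geq2$. Then $c_d(\Gamma;\Z)\geq m-2d$ for all $d\geq0$.
\end{theorem}
\begin{proof}
Since $\Gamma$ has open closure, $\HH_0(\Gamma;\Lambda(K))$ is finite-dimensional over $\Q_p$. Thus $c_0(\Gamma;\Z)=\dim\bG\geq m$. The theorem is trivial if $m\leq2d$, and it follows from Lemma \ref{lemma:base} if $m=2d+1$. We can therefore assume that $d\geq1$ and $m\geq2d+2$, and argue by induction on $m$.

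Choose a basis $e_0,\ldots,e_m$ of $V$ with $Q(e_j)\neq0$ for all $j$. For $v\in V$, let $\fq(v)\subset\fg$ be the Lie algebra of the stabilizer of $v$. The $\fq(e_j)$ have zero intersection. Choose $K$ by applying Lemma \ref{lemma:choosek} to them, and replace $\Gamma$ by $\Gamma\cap K$. Since $m-2d-1\geq1$, Lemma \ref{lemma:gain} (codimension gain) reduces us to proving that $\HH_d(\Gamma;\Lambda(K))$ has codimension at least $m-2d-1$ along each $\ol{\fq(e_j)}$.

Fix $j$. Let $\Omega$ be the set of $v\in V$ with $Q(v)$ positive and $\ol{\fq(v)}=\ol{\fq(e_j)}$. The subspace $\fq(v)$ has constant dimension, and hence varies continuously, for $v$ near $e_j$ in $V\otimes_{\Q}\Q_p$. By Lemma \ref{lemma:choosek}(iii), the set $\Omega$ is $\Gamma$-invariant and contains all $v$ with $Q(v)$ positive that are $p$-adically close enough to $e_j$. Weak approximation shows that it satisfies the hypothesis of Lemma \ref{lemma:arrangement}. As $d\leq m-1$, there is thus a $\Gamma$-map from the $d$-skeleton of $E\Gamma$ to $|\cY(\Omega)|$.

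By Lemma \ref{lemma:poset}, it remains to consider the modules
\begin{equation}
\label{eqn:hyperbolicterm}
\HH_{d-s+1}(\Gamma_U;S_U\otimes\Lambda(K)),
\end{equation}
where $U\in\cY(\Omega)$ has dimension $s\leq d+1$. Set $\bG'=\Res_{F/\Q}\SO(Q|_{U^{\perp}})$ and $\Gamma'=\Gamma\cap\bG'(\Q)$. The group $\bG'$ is normalized by $\Gamma_U$ and fixes $U$ pointwise. Hence $\Gamma'$ acts trivially on $S_U$. Since $U$ contains a vector of $\Omega$, we also have $\ol{\fg'}\subset\ol{\fq(e_j)}$.

The group $\Gamma'$ is an arithmetic hyperbolic lattice of simplest type in dimension $m-s\geq d+1\geq2$. For $t\leq d-s+1$, the inductive hypothesis gives
\[c_t(\Gamma';\Z)\geq(m-s)-2(d-s+1)=m-2d+s-2\geq m-2d-1.\]
Lemma \ref{lemma:stabilizer} now shows that \eqref{eqn:hyperbolicterm} has codimension at least $m-2d-1$ along $\ol{\fq(e_j)}$.
\end{proof}

\subsection{Deducing vanishing}

\begin{proof}[Proof of Theorem \ref{maintheorem:hyperbolic}]
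Only the first part remains. Let $\Lambda=\Lambda(\ol{\Gamma})$. By \eqref{eqn:shapiro} and \eqref{eqn:transfer}, it is enough to prove that $\HH_j(\Gamma_1;\Lambda)=0$ for $j>m/2$, where $\Gamma_1$ is a small neat finite-index subgroup of $\Gamma$.

As in the proof of Theorem \ref{maintheorem:simple}, the group $\HH^k(\Gamma_1;\Lambda)$ is filtered by subquotients of the groups $\Ext^a_{\Lambda}(\HH_d(\Gamma_1;\Lambda),\Lambda)$ with $a+d=k$. If $k<m/2$, then $a+2d\leq2k<m$, so these vanish by Theorem \ref{theorem:stronghyperbolic}. Thus $\HH^k(\Gamma_1;\Lambda)=0$ for $k<m/2$.

Let $Y$ be the compact orientable $m$-manifold obtained from $\Gamma_1\backslash X$ by truncating any cusps. Poincar\'e--Lefschetz duality gives $\HH_j(Y,\partial Y;\Lambda)=0$ for $j>m/2$. To finish the proof, we show that $\HH_j(\partial Y;\Lambda)=0$ for $j\geq1$.

If $\partial Y\neq\emptyset$, then $F=\Q$. Since $\Gamma_1$ is neat, each component of $\partial Y$ is a torus whose fundamental group $\Z^{m-1}$ is a lattice in a unipotent subgroup. Its $p$-adic closure is $H\cong\Z_p^{m-1}$. If $\gamma_1,\ldots,\gamma_{m-1}$ is a basis for $\Z^{m-1}$, then the $\gamma_i-1$ form a regular sequence in $\Z_p[[H]]$. Hence $\HH_j(\Z^{m-1};\Lambda(H))=0$ for $j\geq1$. Since $\Lambda$ is flat over $\Lambda(H)$, the same holds with coefficients in $\Lambda$.
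\end{proof}

\end{document}
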